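\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
\newtheorem{que}[theo]{Question}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hyp}{\mathrm{H}}
\newcommand{\Gap}{\textsc{Gap-Clique}}

\title{Approximating $k$-Clique within $k/\log^7 k$ is Hard\\ under the Clique Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Write $\omega(G)$ for the clique number of $G$. We give a short deterministic reduction that maps an $n$-vertex graph $G$ and a large integer $k$ to a graph $G'$ and an integer $K=K(k)$, in $f(k)\cdot n^{O(k^{0.993})}$ time, so that (1) $\omega(G)\ge k$ implies $\omega(G')\ge K$, and (2) $\omega(G)<k$ implies $\omega(G')<(\log K)^7$. Hence no FPT algorithm approximates $k$-Clique within $k/\log^7k$, unless $k$-Clique can be solved exactly in $f(k)\cdot n^{o(k)}$ time. Under the same hypothesis, for thresholds $s$ between $\log^7k$ and $k$, distinguishing $\omega(G)\ge k$ from $\omega(G)<s$ takes time $n^{s^{\Omega(1)}}$, while exhaustive search takes $n^{O(s)}$. The reduction needs only a two-query locally decodable code. It uses no linearity test and no low-degree test.
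\end{abstract}

\section{Introduction}
The $k$-Clique problem asks whether an $n$-vertex graph $G$ has $\omega(G)\ge k$. Its gap version $\Gap(s)$ asks to distinguish $\omega(G)\ge k$ from $\omega(G)<s(k)$. An algorithm that approximates $k$-Clique within $k/s(k)$ solves this problem, and so does trying all vertex sets of size $s(k)$. Lin~\cite{lin} proved that $\Gap(\lceil k/c\rceil)$ is $W[1]$-hard for every constant $c$. That leaves open how hard the problem is, and for how large a gap.

\begin{que}\label{que}
For which functions $s$ does $\Gap(s)$ require time $n^{s(k)^{\Omega(1)}}$, under an assumption about the exact problem only?
\end{que}

The strongest published answers assume the Exponential Time Hypothesis (ETH) or Gap-ETH~\cite{cck,glrsw2,bkm}. Two preprints of October 2026 refute ETH, and with it Gap-ETH~\cite{openai,claude}. They are not known to affect the \emph{Clique Hypothesis}, which says that $k$-Clique has no $f(k)\cdot n^{o(k)}$-time algorithm for any computable $f$. This hypothesis is a consequence of ETH~\cite{chkx}. We use the following weaker statements, for $0<\beta<1$:
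\[
\Hyp(\beta):\quad \text{$k$-Clique has no $f(k)\cdot n^{O(k^\beta)}$-time algorithm for any computable $f$.}
\]
The Clique Hypothesis implies every $\Hyp(\beta)$, and every $\Hyp(\beta)$ implies $FPT\ne W[1]$.

We answer Question~\ref{que} for all $s$ down to $\log^7k$, subject to a mild regularity condition (Definition~\ref{def:threshold}).

\begin{theo}\label{thm:main}
Assume $\Hyp(0.999)$. Let $s$ be a threshold function and let $f$ be computable.
\begin{itemize}
\item[(i)] If $s(k)\ge(\log k)^7$ for all large $k$, then $\Gap(s)$ has no $f(k)\cdot n^{O(s(k)^{1/300})}$-time algorithm. In particular, $k$-Clique has no FPT approximation within $k/\log^7k$.
\item[(ii)] If $s(k)\ge k^\epsilon$ for some $\epsilon>0$ and all large $k$, then $\Gap(s)$ has no $f(k)\cdot n^{O(s(k)^{1/8})}$-time algorithm. In particular, no constant-factor approximation runs in $f(k)\cdot n^{O(k^{1/8})}$ time.
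\end{itemize}
\end{theo}

An almost exponential gap remains even if the exponent of $k$-Clique is only a small power of $k$.

\begin{theo}\label{thm:weak}
Assume $\Hyp(\beta)$ for some $\beta>0$.
\begin{itemize}
\item[(i)] If $\beta>1/2$, then $\Gap(\lceil(\log k)^c\rceil)$ has no FPT algorithm for some constant $c$.
\item[(ii)] For any such $\beta$, $\Gap(\lceil 2^{(\log\log k)^c}\rceil)$ has no FPT algorithm for some constant $c$.
\end{itemize}
\end{theo}

These results fall short of the two main goals of the area. One is to rule out every $o(k)$-approximation from $FPT\neq W[1]$ alone. The other is to derive from that assumption the Parameterized Inapproximability Hypothesis (PIH)~\cite{pih}, which says that binary CSP with $k$ variables has no FPT approximation scheme. We prove neither, and our assumptions are stronger than $FPT\ne W[1]$.

\subsection{Overview of the reduction}
We begin with the Hadamard code. Give the vertices of $G$ names in $\F_2^{\lceil\log n\rceil}$. Encode a clique $v_1,\ldots,v_k$ by the word $y(z)=\sum_i z_iv_i$, with positions $z\in\F_2^k$. From an arbitrary word $y$ we can try to read the $i$-th vertex at the base point $z$:
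\[
d_i(z)=y(z)+y(z+e_i).
\]
For a codeword this value does not depend on $z$. The usual way to obtain that independence is to test that $y$ is close to a codeword. We test the independence itself.

Make one group of vertices for every \emph{pair} $(z,z')$ of positions. A vertex of this group assigns values to $y(z)$ and $y(z')$. Vertices that assign different values to the same position are not adjacent. A vertex of group $(z,z')$ and a vertex of group $(z+e_i,z'+e_j)$ together determine $d_i(z)$ and $d_j(z')$. We join them only if the relevant test passes:
\begin{itemize}
\item[(T1)] for $i=j$, the two values are equal;
\item[(T2)] for $i\ne j$, the two values are adjacent vertices of $G$.
\end{itemize}
Suppose a clique meets more than $5/6$ of the $4^k$ groups. The base points $z$ and $z'$ range independently, so (T1) forces each $d_i$ to take a single value $v_i$ at most base points. Then (T2) forces $v_1,\ldots,v_k$ to be a clique of $G$. This already gives a constant gap.

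Two obstacles separate this example from Theorem~\ref{thm:main}.
\begin{itemize}
\item[(P1)] The number of groups is exponential in $k$.
\item[(P2)] The gap is only $5/6$.
\end{itemize}
The argument above never used that the code is linear or testable. So for (P1) we may substitute any code in which two positions reveal a message symbol. There is such a code of length polynomial in $k$ whose symbols are only about $k^{0.71}$ times as long as a vertex name. For (P2), we let each group contain $L$ pairs of positions, with $L$ a small power of $k$. There is room for $2^{\Omega(L)}$ groups such that any $k^{O(1)}$ of them cover more than $5/6$ of all pairs. A vertex of the new graph is still described by $o(k)\log n$ bits, so an FPT algorithm for the new instance solves the old one in $f(k)\cdot n^{o(k)}$ time.

\subsection{Related work}
Karthik and Khot~\cite{kk} extended Lin's $W[1]$-hardness result to ratios $k^{o(1)}$. Chen, Feng, Laekhanukit and Liu~\cite{cfll} reproved this with Sidon sets, which also avoids testing in the case of the Hadamard code.

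The closest earlier work is that of Lin, Ren, Sun and Wang~\cite{lrsw}. The idea of using a two-query code with long symbols for this problem is theirs. Their results are stated under ETH, but their reduction starts from $k$-Clique and so applies under the Clique Hypothesis. It gives the lower bound $n^{k^{\Omega(1/\log\log k)}}$ for a constant gap, and rules out an FPT ratio of the form $k/(\log k)^{\Theta(\log\log\log k)}$. To our knowledge these were the best bounds under that hypothesis.

Their framework requires a code that is also locally testable and that decodes sums of two message symbols. Their code has length $k^{\Theta(\log\log k)}$ and symbols of size $k^{0.54}$. The new ingredient here is the test on pairs of independent base points, which removes both requirements. This lets us use codes of polynomial length, and also codes with symbols of size $k^\epsilon$. They further show that if no constant gap can be decided in $f(k)\cdot n^{O(\sqrt k)}$ time, then PIH holds. So the exponent $1/8$ in Theorem~\ref{thm:main}(ii) cannot be raised to $1/2$ without proving PIH.

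Guruswami, Lin, Ren, Sun and Wu~\cite{glrsw1,glrsw2} proved PIH, and the lower bound $n^{k^{1-o(1)}}$ for a constant gap, under ETH. Bafna, Karthik and Minzer~\cite{bkm} sharpened the running-time bounds. These proofs use the structure of the underlying NP-hard problem and do not start from an arbitrary graph.

Our other ingredients are known. The graph is of FGLSS type~\cite{fglss}, and amplification by a disperser is used as in~\cite{cck,lrsw}. The first code comes from simultaneous-message protocols~\cite{bgkl}; see~\cite{hr} for its use in private information retrieval. The second is the Dvir--Gopi scheme~\cite{dg}, simplified in the manner of~\cite{abl}, with the polynomials of~\cite{bbr} taken for prime powers of very different sizes.

\section{Preliminaries}
Graphs are simple and have $n\ge2$ vertices. Logarithms are to base $2$, and $[k]=\{1,\ldots,k\}$. An FPT algorithm runs in $f(k)\cdot n^{O(1)}$ time for a computable $f$. Let $h$ be the binary entropy function. For $0\le t\le m/2$ we use the standard estimates
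\begin{equation}\label{eq:entropy}
\frac{2^{h(t/m)m}}{m+1}\le\binom mt\le\sum_{j\le t}\binom mj\le 2^{h(t/m)m}.
\end{equation}

\begin{definition}[Threshold function]\label{def:threshold}
A \emph{threshold function} is a computable function $s:\mathbb N\to\mathbb N$ that tends to infinity and satisfies $s(k)\le k$ and $s(k+1)\le2s(k)$ for all large $k$. An algorithm for $\Gap(s)$ must, for all large $k$, accept $(G,k)$ if $\omega(G)\ge k$ and reject it if $\omega(G)<s(k)$.
\end{definition}

\begin{definition}[Two-query code]\label{def:code}
A \emph{$(k,M,a)$-code} consists of a set $Z$ of $M$ positions, permutations $\pi_1,\ldots,\pi_k$ of $Z$, and maps
\[
C_z:\{0,1\}^k\to\{0,1\}^a,\qquad D_{i,z}:\{0,1\}^a\times\{0,1\}^a\to\{0,1\}\qquad(z\in Z,\ i\in[k])
\]
such that $D_{i,z}\bigl(C_z(x),C_{\pi_i(z)}(x)\bigr)=x_i$ for all $x$, $i$ and $z$.
\end{definition}

Setting unused message bits to zero turns a $(k,M,a)$-code into a $(k',M,a)$-code for any $k'\le k$. The Appendix contains proofs of the following two constructions. Both are computable from their parameters.

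\begin{lemma}\label{lem:ball}
For all $w\ge1$ and $m\ge2w$ there is a $\bigl(\binom m{2w},\,2^m,\,a\bigr)$-code with $a\le2^{h(w/m)m}$.
\end{lemma}

\begin{lemma}\label{lem:mv}
For every $w\ge1$ and every power of two $b\ge2$ there is a $\bigl(2^{bw},M,a\bigr)$-code with $\log M\le(w2^b)^b$ and $a\le2^{4w+1}$.
\end{lemma}

\section{Gap-reduction from $k$-Clique to \Gap}

\begin{theo}\label{thm:red}
There is a deterministic algorithm with the following behavior. Its input is an $n$-vertex graph $G$, a $(k,M,a)$-code with $k\ge2$, and positive integers $L$ and $K\le2^{L/8}$. It outputs a graph $G'$ with at most $K\cdot n^{4aL}$ vertices such that
\begin{itemize}
\item if $\omega(G)\ge k$, then $\omega(G')\ge K$;
\item if $\omega(G)<k$, then $\omega(G')<s_0$, where $s_0=\lceil8M^2/L\rceil+1$.
\end{itemize}
Its running time is $g(k,M,a,L)\cdot n^{O(aL)}$ for a computable function $g$.
\end{theo}

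Fix such an input. We first choose the groups.

\begin{lemma}\label{lem:cover}
There are sets $T_1,\ldots,T_K\subseteq Z\times Z$, each of size at most $L$, such that
\[
\Bigl|\bigcup_{r\in S}T_r\Bigr|>\tfrac56M^2\qquad\text{for every $S\subseteq[K]$ with $|S|=s_0$.}
\]
\end{lemma}
\begin{proof}
Let each $T_r$ consist of $L$ uniformly random elements of $Z\times Z$, with all choices independent. Fix $S$ of size $s_0$ and a set $P\subseteq Z\times Z$ with $|P|\le\frac56M^2$. Since $(5/6)^4<1/2$, the probability that $T_r\subseteq P$ for all $r\in S$ is at most $2^{-Ls_0/4}$. There are at most $K^{s_0}\le2^{Ls_0/8}$ choices of $S$ and at most $2^{M^2}$ choices of $P$. The total failure probability is therefore at most $2^{M^2-Ls_0/8}<1$.
\end{proof}

\noindent\textit{Construction of the tests.}
Let $\ell=\lceil\log n\rceil$, identify $V(G)$ with a subset of $\{0,1\}^\ell$, and put $\Sigma=(\{0,1\}^a)^\ell$. We apply the code separately to each of the $\ell$ bits of a name. Thus for $v=(v_1,\ldots,v_k)\in(\{0,1\}^\ell)^k$ we write
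\[
C_z(v)=\bigl(C_z(v_1[t],\ldots,v_k[t])\bigr)_{t\in[\ell]}\in\Sigma,
\]
and we extend $D_{i,z}$ coordinatewise to a map $\Sigma\times\Sigma\to\{0,1\}^\ell$. Definition~\ref{def:code} gives
\begin{equation}\label{eq:decode}
D_{i,z}\bigl(C_z(v),C_{\pi_i(z)}(v)\bigr)=v_i .
\end{equation}
A \emph{partial word} is a map $y$ from a subset of $Z$ to $\Sigma$. Whenever $z$ and $\pi_i(z)$ both lie in its domain, define
\[
d^y_i(z)=D_{i,z}\bigl(y(z),y(\pi_i(z))\bigr).
\]
Call $y$ \emph{valid} if the following hold for all $i,j,z,z'$ for which $d_i^y(z)$ and $d_j^y(z')$ are both defined.
\begin{description}
\item[(C1)] If $i=j$, then $d_i^y(z)=d_j^y(z')$.
\item[(C2)] If $i\ne j$, then $d_i^y(z)$ and $d_j^y(z')$ are adjacent vertices of $G$.
\end{description}

\noindent\textit{Construction of the graph.}
Take $T_1,\ldots,T_K$ from Lemma~\ref{lem:cover}. Let $Z_r$ be the set of positions that occur in some pair of $T_r$, so $|Z_r|\le2L$. The vertices of $G'$ are all pairs $(r,y)$ with $r\in[K]$ and $y:Z_r\to\Sigma$. Two vertices $(r,y)$ and $(r',y')$ are adjacent if and only if
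\begin{itemize}
\item $r\ne r'$,
\item $y$ and $y'$ agree on $Z_r\cap Z_{r'}$, and
\item the partial word $y\cup y'$ is valid.
\end{itemize}
Since $2^\ell\le n^2$, the graph has at most $K\cdot2^{2La\ell}\le K\cdot n^{4aL}$ vertices.

\begin{lemma}\label{lem:comp}
If $\omega(G)\ge k$, then $\omega(G')\ge K$.
\end{lemma}
\begin{proof}
Let $v=(v_1,\ldots,v_k)$ list a clique of $G$, and put $y(z)=C_z(v)$ for all $z\in Z$. By~\eqref{eq:decode}, $d_i^y(z)=v_i$ for all $i$ and $z$. So every restriction of $y$ is valid, and the $K$ vertices $(r,y|_{Z_r})$ are pairwise adjacent.
\end{proof}

\begin{lemma}\label{lem:sound}
If $\omega(G')\ge s_0$, then $\omega(G)\ge k$.
\end{lemma}
\begin{proof}
A clique of size $s_0$ has the form $\{(r,y_r):r\in S\}$ with $|S|=s_0\ge2$. The words $y_r$ agree pairwise, so their union is a partial word $y$. Write $d_i=d_i^y$ and $P=\bigcup_{r\in S}T_r$. By Lemma~\ref{lem:cover}, $P$ misses fewer than $M^2/6$ pairs. For $i,j\in[k]$, let
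\[
P_{ij}=\{(z,z')\in P:(\pi_i(z),\pi_j(z'))\in P\}.
\]
The map $(z,z')\mapsto(\pi_i(z),\pi_j(z'))$ is a permutation of $Z\times Z$. Hence
\begin{equation}\label{eq:dense}
|(Z\times Z)\setminus P_{ij}|<M^2/3 .
\end{equation}

\noindent\textit{Claim 1.} For $(z,z')\in P_{ij}$, the values $d_i(z)$ and $d_j(z')$ are defined and satisfy (C1) and (C2).

\smallskip
\noindent\textit{Proof of Claim 1.} Choose $r,r'\in S$ with $(z,z')\in T_r$ and $(\pi_i(z),\pi_j(z'))\in T_{r'}$. If $r'=r$, replace $r'$ by any other element of $S$. In either case $r\ne r'$, and $Z_r\cup Z_{r'}$ contains the four positions $z,z',\pi_i(z),\pi_j(z')$. The word $y_r\cup y_{r'}$ is a restriction of $y$. It is valid because $(r,y_r)$ and $(r',y_{r'})$ are adjacent. This proves the claim.

\smallskip
Fix $i\in[k]$. By~\eqref{eq:dense} and averaging, there is $z_i^*\in Z$ such that the set
\[
U_i=\{z:(z,z_i^*)\in P_{ii}\}
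\]
has more than $2M/3$ elements. Put $v_i=d_i(z_i^*)$. Claim~1 and (C1) give $d_i(z)=v_i$ for all $z\in U_i$.

Now let $i\ne j$. The set $U_i\times U_j$ has more than $4M^2/9>M^2/3$ elements. By~\eqref{eq:dense} it contains a pair $(z,z')\in P_{ij}$. Claim~1 and (C2) show that $v_i=d_i(z)$ and $v_j=d_j(z')$ are adjacent vertices of $G$. So $v_1,\ldots,v_k$ are pairwise adjacent, and in particular distinct.
\end{proof}

\subsection{Derandomization}
The sets in Lemma~\ref{lem:cover} do not depend on $G$. We find them by trying all families and checking all sets $S$, which takes time bounded by a computable function of $M$ and $L$. Each adjacency of $G'$ is then decided from the tables of the code and the adjacency matrix of $G$. This gives the stated running time. Together with Lemmas~\ref{lem:comp} and~\ref{lem:sound}, it completes the proof of Theorem~\ref{thm:red}.

\subsection{Putting everything together}
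In each proof below we turn an algorithm for the gap problem into an algorithm for $k$-Clique. We may assume that $k$ is large, since bounded values of $k$ are handled by exhaustive search. All parameters of the reduction are computable from $k$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w$ be the least integer with $\binom{6w}{2w}\ge k$, and put $m=6w$. We have $h(1/3)>0.9182$ and $h(1/6)<0.651$. The minimality of $w$, estimate~\eqref{eq:entropy} and Lemma~\ref{lem:ball} give a $(k,M,a)$-code with
\[
k\ge2^{0.918m},\qquad M=2^m,\qquad a\le2^{0.651m}.
\]

(i) Put $L=\lceil2^{0.26m}\rceil$ and $K^*=\lfloor2^{L/8}\rfloor$. For large $m$,
\[
s_0=\lceil8\cdot4^m/L\rceil+1\le2^{1.75m}\le(L/9)^7\le(\log K^*)^7 .
\]
Also $aL=O(2^{0.911m})=O(k^{0.993})$. Theorem~\ref{thm:red} with $K=K^*$ is therefore the reduction described in the abstract.

For the given function $s$, let $K$ be the least integer with $s(K)\ge s_0$. Then $K\le K^*$, because $s(K^*)\ge(\log K^*)^7\ge s_0$. Since $K$ tends to infinity with $k$, we also have $s(K)\le2s(K-1)<2s_0$. Apply Theorem~\ref{thm:red}. If $\omega(G)\ge k$, then $\omega(G')\ge K$. Otherwise $\omega(G')<s_0\le s(K)$. An algorithm for $\Gap(s)$ with exponent $O(s(K)^{1/300})$, run on $(G',K)$, thus decides $k$-Clique in time $f'(k)\cdot n^{O(e)}$, where $f'$ is computable and
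\[
e=aL\cdot s_0^{1/300}=O\bigl(2^{(0.911+1.75/300)m}\bigr)=O(2^{0.917m})=O(k^{0.999}).
\]
This contradicts $\Hyp(0.999)$.

(ii) Put $s_1=8\cdot4^m+1$, and let $K$ be the least integer with $s(K)\ge s_1$. Then $K\le\lceil s_1^{1/\epsilon}\rceil$ and $s(K)<2s_1$. Take $L=\lceil8\log K\rceil=O(m)$. We have $K\le2^{L/8}$ and $s_0\le s_1$, so Theorem~\ref{thm:red} again reduces $(G,k)$ to the instance $(G',K)$ of $\Gap(s)$. The resulting exponent for $k$-Clique is
\[
O\bigl(aL\cdot s_1^{1/8}\bigr)=O\bigl(m\,2^{0.901m}\bigr)=O(k^{0.999}),
\]
which gives the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
(i) The ratio $h(x)/h(2x)$ tends to $1/2$ as $x\to0$. Choose an integer $C\ge4$ and a number $\delta>0$ with $h(1/C)/h(2/C)<\beta-\delta$. Let $w$ be the least integer with $\binom{Cw}{2w}\ge k$, and put $m=Cw$. By~\eqref{eq:entropy}, $\log k=(h(2/C)-o(1))m$. Lemma~\ref{lem:ball} then gives a code with $M=k^{O(1)}$ and $a\le k^{\beta-\delta}$.

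Apply Theorem~\ref{thm:red} with $L=\lceil k^\delta\rceil$ and $K=\lfloor2^{L/8}\rfloor$. We get $s_0=k^{O(1)}\le(\log K)^c$ for a constant $c$, and $aL=O(k^\beta)$. So an FPT algorithm for the gap problem contradicts $\Hyp(\beta)$.

(ii) Fix a power of two $b\ge5/\beta$, and let $w$ be the least integer with $2^{bw}\ge k$. Lemma~\ref{lem:mv} gives a code with $\log M=O((\log k)^b)$ and $a=O(k^{4/b})$. Apply Theorem~\ref{thm:red} with $L=\lceil k^{1/b}\rceil$ and $K=\lfloor2^{L/8}\rfloor$. Since $\log\log K=\Theta(\log k)$, we get $s_0\le2^{(\log\log K)^{b+1}}$ for large $k$. Moreover $aL=O(k^{5/b})=O(k^\beta)$, and we conclude as in (i).
\end{proof}

The gap carries over to every hereditary property on the $W[1]$-hard side of the dichotomy of Khot and Raman~\cite{kr}.

\begin{cor}
Assume $\Hyp(0.999)$. Let $\Pi$ be a class of graphs closed under induced subgraphs. Suppose $\Pi$ contains all complete graphs but not all edgeless graphs, or vice versa. Then for some constant $c$, no FPT algorithm distinguishes, for all large $k$, graphs that have a $k$-vertex induced subgraph in $\Pi$ from graphs whose induced subgraphs in $\Pi$ all have fewer than $(\log k)^c$ vertices.
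\end{cor}
\begin{proof}
By complementing, we may assume that $\Pi$ contains all complete graphs and omits the edgeless graph on $t$ vertices. A $k$-clique is then an induced subgraph in $\Pi$. If $\omega(G)<s=\lceil(\log k)^7\rceil$, Ramsey's theorem shows that every induced subgraph of $G$ in $\Pi$ has fewer than $\binom{s+t-2}{t-1}\le s^{t-1}$ vertices. Take $c=7t$ and apply Theorem~\ref{thm:main}(i).
\end{proof}

\section{Conclusion}
A two-query code is enough to create an exponential gap for the clique number. Under the Clique Hypothesis, the best exponent of $n$ for $\Gap(s)$ is therefore a fixed power of $s(k)$ or more, and at most $O(s(k))$, throughout the range $\log^7k\le s(k)\le k$. Any improved code meeting Definition~\ref{def:code} can be substituted directly into Theorem~\ref{thm:red}.

Ruling out every $o(k)$-approximation appears to need a different idea. In our construction two groups decode only some of the $k$ vertices. Color each pair of groups by the set of indices it decodes. If the number of groups grows while $k$ stays fixed, Ramsey's theorem yields arbitrarily many groups among which some index is never decoded. A test that is sensitive to all $k$ vertices, yet reads only $o(k)\log n$ bits, would avoid this obstacle. We do not know such a test for arbitrary graphs.

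\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:ball}]
Index the message bits by the sets $I\subseteq[m]$ of size $2w$. Let $Z=\F_2^m$ and $\pi_I(z)=z+\mathbf 1_I$. For a message $x$, define over $\F_2$
\[
p_x(z)=\sum_{|I|=2w}x_I\prod_{j\in I}z_j .
\]
Let $C_z(x)$ list the values $p_x(z+\mathbf 1_J)$ for all $J\subseteq[m]$ with $|J|\le w$. Its length is at most $2^{h(w/m)m}$ by~\eqref{eq:entropy}. For every $I$ and $z$,
\[
\sum_{J\subseteq I}p_x(z+\mathbf 1_J)=x_I .
\]
Indeed, the monomial of a set $I'\ne I$ omits some variable indexed by $I$, so its contributions cancel in pairs. The monomial of $I$ equals $1$ for exactly one $J$. Every $J\subseteq I$ has $|J|\le w$ or $|I\setminus J|\le w$. So each term of the sum is listed in $C_z(x)$ or in $C_{z+\mathbf 1_I}(x)$, and the decoder adds these terms.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mv}]
Put $B=2^b$ and index the message bits by the strings $u\in[B]^w$. Let $\Delta(u,u')$ denote Hamming distance. For a power $q$ of a prime $p$, let
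\[
\mathcal I_q=\{(J,y):J\subseteq[w],\ |J|<q,\ y\in[B]^J\}.
\]
Define $\alpha^q_u,\gamma^q_u\in\F_p^{\mathcal I_q}$ by
\[
\alpha^q_u(J,y)=(-1)^{|J|}\cdot\mathbf 1[u_j\ne y_j\text{ for all }j\in J],\qquad
\gamma^q_u(J,y)=\mathbf 1[u|_J=y].
\]
Write $\Delta=\Delta(u,u')$. For $j<q$, Lucas' theorem gives $\binom\Delta j\equiv\binom{\Delta\bmod q}{j}\pmod p$. Hence, in $\F_p$,
\begin{equation}\label{eq:lucas}
\alpha^q_u\cdot\gamma^q_{u'}=\sum_{j<q}(-1)^j\binom\Delta j=\mathbf 1[q\text{ divides }\Delta].
\end{equation}

Let $c\ge1$ be the least power of $3$ with $bc>w$, so that $c-1\le3w/b$. We use~\eqref{eq:lucas} over $\F_2$ with $q=b$, and over $\F_3$ with $q=c$. Put $Z=\F_2^{\mathcal I_b}$, $\pi_u(z)=z+\alpha^b_u$, and
\[
C_z(x)=\sum_{u'}x_{u'}\,(-1)^{z\cdot\gamma^b_{u'}}\,\gamma^c_{u'}\ \in\ \F_3^{\mathcal I_c}.
\]
Then, in $\F_3$,
\[
\alpha^c_u\cdot\bigl(C_z(x)-C_{\pi_u(z)}(x)\bigr)
=2\sum_{u'}x_{u'}(-1)^{z\cdot\gamma^b_{u'}}\,\mathbf 1[b\mid\Delta(u,u')]\,\mathbf 1[c\mid\Delta(u,u')].
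\]
The numbers $b$ and $c$ are coprime and $\Delta(u,u')\le w<bc$, so only $u'=u$ contributes. The right side is therefore $\pm2x_u$, which is nonzero exactly when $x_u=1$. This defines the decoder.

Finally, $\log M=|\mathcal I_b|\le b(wB)^{b-1}\le(wB)^b$ and $|\mathcal I_c|\le2^wB^{c-1}\le2^{4w}$. Storing each element of $\F_3$ in two bits gives $a\le2^{4w+1}$.
\end{proof}

\end{document}
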